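\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mC}{\mathcal{C}}
\newcommand{\mO}{\mathcal{O}}
\newcommand{\bj}{\mathbf{j}}
\DeclareMathOperator{\spec}{spec}

\title{\textbf{MacWilliams Identities for Chain Supports, with an
Application to Artin's Conjecture on Diagonal Forms}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

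\maketitle

\begin{abstract}
Artin's conjecture predicts that $r$ diagonal forms of degree $k$ over $\Q_p$
in more than $rk^2$ variables have a common non-trivial zero. We prove this
for every odd $k$, every $r$ and every prime $p$. The statement was previously
known for $r \le 2$. More generally, we establish the conjecture whenever $-1$
is a $k$-th power in $\Q_p$, which includes systems of diagonal quadratic forms
for $p \equiv 1 \pmod 4$. In odd degree we also show that
$(1+o(1))\,rk\log_2 k$ variables suffice as $k \to \infty$, uniformly in $r$
and $p$, and the leading constant is best possible. The proofs attach to a
system without zeros a sequence of additive codes, and bound the sizes of their
duals through the MacWilliams identities of a chain support. In even degree we
obtain further cases of the conjecture, among them all degrees over $\Q_2$
other than the powers of $2$, and we prove the conjectured bound in general up
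to a logarithmic factor.
\end{abstract}

\section*{Introduction and motivations}

A diagonal system of degree $k \ge 2$ over a field $K$ is a system of equations
\begin{equation}\label{system}
a_{h1}x_1^k+a_{h2}x_2^k+\cdots+a_{hn}x_n^k=0, \qquad 1 \le h \le r,
\end{equation}
with coefficients in $K$. It is called anisotropic if its only solution in
$K^n$ is zero. We denote by $\nu_K(r,k)$ the supremum of the numbers $n$ for
which an anisotropic system exists, and we write $\nu_p(r,k)$ when $K=\Q_p$.
Artin's conjecture on $p$-adic forms, specialized to (\ref{system}), asserts
that
\begin{equation}\label{artin}
\nu_p(r,k) \le rk^2.
\end{equation}
The conjecture fails for arbitrary forms \cite{Ter}, and also for diagonal
systems whose equations have different degrees \cite{Woo}. For systems of the
shape (\ref{system}) it has been open since the work of Davenport and Lewis in
the 1960s.

Davenport and Lewis proved (\ref{artin}) for $r=1$ in \cite{DL1}, and for
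$r=2$ and odd $k$ in \cite{DL2}. Most even degrees for $r=2$ were treated by
Br\"udern and Godinho \cite{BG2}, and three cubic equations were treated by
Stevenson \cite{Ste} for $p \neq 3,7$. For general $r$ the inequality holds
when $p$ is large in terms of both $r$ and $k$, by \cite{AK}, and
$p>k^{2r+2}$ is enough by \cite{ABC}. To our knowledge, the best bounds valid
for all primes have order $r^2k\log k$ for odd $k$ (see \cite{DL3,LPW}), and
order $rk^3\log(rk)$ or $r^2k^2$ in general (see \cite{LPW} and
\cite{BG1,Kna,Ski}, respectively). None of these is linear in $r$. Heath-Brown
\cite{HB} asks whether $4r+1$ variables always suffice for $r$ quadratic forms,
and points out that the answer is unknown even for diagonal ones. For systems
of arbitrary cubic forms, Dietmann \cite{Die} has recently obtained a bound of
order $r^2$ when $p \ge 5$.

The usual approach is to find a non-singular solution modulo a small power of
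$p$ and then lift it. Much of the loss in $r$ comes from ensuring
non-singularity. In this paper we avoid that step by treating the problem as
one on additive codes. Putting $y_i=x_i^k$ makes (\ref{system}) linear, and its
solutions modulo a high power of $p$ form a code. Whether $y_i$ is a $k$-th
power is decided by the position and the value of its leading digit in a
suitable base.

The position of the leading digit is a chain support in the sense of Ravagnani
\cite{Rav}. The idea that we take from \cite{Rav} is that a support with values
in a lattice induces a dual support on the character group, and that character
sums over the level sets of the former are controlled by the latter. For a
chain, this reduces the positivity of a Fourier transform on an arbitrarily
large group to a condition on a single digit. The paper is organized as
follows.

In Section \ref{secchain} we recall chain supports and define the depth of a
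code with respect to a set of leading digits. In Section \ref{secmw} we
establish the corresponding MacWilliams identities. In Section \ref{secbounds}
we deduce that a code of small depth has a large dual, and we add a rank bound
for digit sets that are not symmetric. In Section \ref{sectransfer} we show
that an anisotropic system yields codes of bounded depth over arbitrarily long
chains.

Section \ref{secodd} contains the main result, Theorem \ref{main}. If $-1$ is a
$k$-th power in $\Q_p$, then
$$\nu_p(r,k) \ \le \ rk \cdot \min\{k, \ 2\log_2(2k)\} \qquad \mbox{for all } r \ge 1.$$
In particular, (\ref{artin}) holds for every odd degree, every prime and every
number of equations. We also answer Heath-Brown's question for diagonal forms
when $p \equiv 1 \pmod 4$, and we extend to systems the sharp asymptotic bound
that Tiet\"av\"ainen \cite{Tie} proved for one equation of odd degree.

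In Section \ref{seceven} we turn to even degrees, where we do not settle
(\ref{artin}) completely. We prove it in several further cases, and we show
that $\nu_p(r,k) \le 5rk^2\ln(5rk^2)$ always holds. Finally, in Section
\ref{secns} we derive the existence of non-singular $p$-adic solutions, which
is the local input that the circle method requires.

Several ingredients have well-known precedents. The positivity argument is
Delsarte's linear programming method \cite{Del}, used multiplicatively as in
Lov\'asz's work on Shannon capacity \cite{Lov}. Non-negative exponential sums
supported on the cubes of a cyclic group were constructed by Matolcsi and Ruzsa
\cite{MR}. The rank argument is that of Haemers \cite{Hae}, in the form used
for directed graphs in \cite{CFGLS,Alo}. Letting the number of digits tend to
infinity is modelled on Lang's treatment of power series fields \cite{Lan}. Our
contribution is to combine these tools along a chain and to bring them to bear
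on (\ref{system}).


\section{Codes and Chain Supports}\label{secchain}

Let $(G,+)$ be a finite abelian group, and let $\hat G$ be the group of
homomorphisms $G \to \C^*$. We view $\chi=(\chi_1,...,\chi_n) \in \hat G^n$ as
the character $g \mapsto \prod_i\chi_i(g_i)$ of $G^n$.

\begin{definition}
A \textbf{code} of length $n$ over $G$ is a subgroup $\mC \subseteq G^n$. Its
\textbf{dual} $\mC^* \subseteq \hat G^n$ consists of the characters that are
trivial on $\mC$.
\end{definition}

We will use the standard facts that $|\mC^*|=|G|^n/|\mC|$, that a non-trivial
character of a finite group sums to zero over that group, and that
\begin{equation}\label{orth}
\sum_{\chi \in \mC^*}\chi(g)=
\begin{cases} |\mC^*| & \mbox{if } g \in \mC, \\ 0 & \mbox{if } g \in G^n \setminus \mC. \end{cases}
\end{equation}

\begin{notation}\label{notchain}
Until the end of Section \ref{secbounds} we fix a non-trivial finite abelian
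group $D$, a chain of subgroups
$$\{0\}=G_0 \subsetneq G_1 \subsetneq \cdots \subsetneq G_N=G,$$
and, for $1 \le j \le N$, a surjective homomorphism $\delta_j:G_j \to D$ with
kernel $G_{j-1}$. Thus $|G_j|=|D|^j$. We also fix a non-empty set
$T \subseteq D \setminus \{0\}$. We call $D$ the \textbf{digit group} and $T$
the \textbf{digit set}.
\end{notation}

The following two maps are the chain support and its dual from
\cite[Section 3]{Rav}. The partitions that they induce appear earlier in
\cite{ZE}.

\begin{definition}
The \textbf{support} of $g \in G$ is the smallest member $G_j$ of the chain
that contains $g$. Its index $j$ is the \textbf{weight} $\omega(g)$. The
\textbf{dual support} of $\chi \in \hat G$ is the largest member $G_s$ of the
chain on which $\chi$ is trivial. We denote its index $s$ by $s(\chi)$.
\end{definition}

We need to record slightly more than the support of an element.

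\begin{definition}
The \textbf{leading digit} of a non-zero $g \in G$ is $\delta_{\omega(g)}(g)$.
We say that $g \in G$ is \textbf{admissible} if $g=0$ or its leading digit lies
in $T$. A vector in $G^n$ is admissible if all its entries are. The
\textbf{depth} of a code $\mC \subseteq G^n$ is the least $b$ such that every
admissible element of $\mC$ lies in $G_b^n$.
\end{definition}

\begin{example}
Take $G=\Z/p^N\Z$, $G_j=p^{N-j}G$ and $D=\Z/p\Z$, and let $\delta_j$ send
$p^{N-j}u$ to the class of $u$. The leading digit of $g \ne 0$ is then the
first non-zero digit of its $p$-adic expansion. A code has depth at most $b$
precisely when all its admissible elements are divisible by $p^{N-b}$.
\end{example}


\section{MacWilliams Identities for Leading Digits}\label{secmw}

In this section we express the number of admissible codewords with prescribed
weights as a sum over the dual code, and we compute the coefficients that
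occur.

\begin{notation}
Let $E_0:=\{0\}$ and $E_j:=\delta_j^{-1}(T)$ for $1 \le j \le N$, so that $E_j$
is the set of admissible elements of weight $j$. For
$\bj=(j_1,...,j_n) \in \{0,...,N\}^n$ and a code $\mC \subseteq G^n$ we put
$$E_\bj:=E_{j_1}\times\cdots\times E_{j_n}, \qquad W_\bj(\mC):=|\mC \cap E_\bj|.$$
The \textbf{normalized Krawtchouk coefficients} are the numbers
$$\kappa_j(\chi):=\frac{1}{|E_j|}\sum_{g \in E_j}\chi(g), \qquad 0 \le j \le N, \ \ \chi \in \hat G.$$
\end{notation}

\begin{definition}
The \textbf{spectrum} of $T$ is the set of complex numbers
$$\spec(T):=\Big\{ \frac{1}{|T|}\sum_{t \in T}\psi(t) \ : \ \psi \in \hat D \mbox{ non-trivial}\Big\}.$$
\end{definition}

The next result shows that the dual support of $\chi$ determines all the
coefficients $\kappa_j(\chi)$ with at most one exception.

\begin{theorem}[MacWilliams Identities]\label{mw}
The following hold.
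\begin{enumerate}
\item For every code $\mC \subseteq G^n$ and every $\bj \in \{0,...,N\}^n$,
$$|\mC^*| \ \frac{W_\bj(\mC)}{|E_\bj|} \ = \ \sum_{\chi \in \mC^*} \ \prod_{i=1}^n \kappa_{j_i}(\chi_i).$$
\item Let $\chi \in \hat G$ and $s:=s(\chi)$. Then $\kappa_j(\chi)=1$ for
$j \le s$, and $\kappa_j(\chi)=0$ for $j \ge s+2$. If $s<N$, then
$\kappa_{s+1}(\chi) \in \spec(T)$.
\end{enumerate}
\end{theorem}

\begin{proof}
Part 1 is obtained by averaging (\ref{orth}) over $g \in E_\bj$.

For part 2, if $j \le s$ then $\chi$ is trivial on $G_j \supseteq E_j$. If
$j \ge s+2$, then $\chi$ is non-trivial on $G_{j-1}$. It therefore sums to zero
over every coset of $G_{j-1}$, and $E_j$ is a union of such cosets. Finally,
let $j=s+1 \le N$. Then $\chi$ is trivial on $\ker(\delta_j)$ but not on $G_j$,
so its restriction to $G_j$ is $\psi\circ\delta_j$ for a non-trivial
$\psi \in \hat D$. All fibres of $\delta_j$ have the same size, and hence
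$\kappa_j(\chi)=|T|^{-1}\sum_{t \in T}\psi(t)$.
\end{proof}


\section{Bounds for Codes of Small Depth}\label{secbounds}

We now show that the dual of a code of bounded depth grows exponentially in
$nN$. The rate of growth is read off from the digit set.

\begin{theorem}\label{lp}
Let $\theta>1$ be a real number, and assume that one of the following holds.
\begin{enumerate}[label=(\Alph*)]
\item\label{cA} Every $\lambda \in \spec(T)$ is real and satisfies $\lambda \ge -1/(\theta-1)$.
\item\label{cB} Every $\lambda \in \spec(T)$ satisfies $|\lambda| \le 1/(n(\theta-1))$.
\end{enumerate}
Let $0 \le b \le N$. Then every code $\mC \subseteq G^n$ of depth at most $b$
has $|\mC^*| \ge \theta^{n(N-b)}$.
\end{theorem}

\begin{proof}
Put $m_0:=1$ and $m_j:=\theta^j-\theta^{j-1}$ for $1 \le j \le N$. These
numbers are positive, and $m_0+\cdots+m_s=\theta^s$ for all $s$. For
$\chi \in \hat G$ define $f(\chi):=\sum_{j=0}^N m_j\kappa_j(\chi)$. We multiply
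the identity in part 1 of Theorem \ref{mw} by $m_{j_1}\cdots m_{j_n}$ and sum
over $\bj$. This gives
\begin{equation}\label{summed}
|\mC^*| \ \sum_{\bj} m_{j_1}\cdots m_{j_n}\frac{W_\bj(\mC)}{|E_\bj|}
\ = \ \sum_{\chi \in \mC^*} \ \prod_{i=1}^n f(\chi_i).
\end{equation}
We always have $W_\bj(\mC) \le |E_\bj|$. By the assumption on the depth,
$W_\bj(\mC)=0$ unless all entries of $\bj$ are at most $b$. Hence the left-hand
side of (\ref{summed}) is a real number not exceeding
$$|\mC^*| \, (m_0+\cdots+m_b)^n=|\mC^*| \, \theta^{nb}.$$

We turn to the right-hand side. By part 2 of Theorem \ref{mw}, the value of $f$
at the trivial character is $\theta^N$. If $\chi \in \hat G$ is non-trivial and
$s=s(\chi)$, then
$$f(\chi)=\theta^s+m_{s+1}\lambda=\theta^s\big(1+(\theta-1)\lambda\big)
\qquad \mbox{for some } \lambda \in \spec(T).$$
Under \ref{cA}, all values of $f$ are therefore real and non-negative. Under
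\ref{cB}, the argument of every non-zero value of $f$ has absolute value at
most $\arcsin(1/n) \le \pi/(2n)$. In both cases, every product of $n$ values of
$f$ has non-negative real part. Keeping only the trivial character of $G^n$, we
see that the real part of the right-hand side of (\ref{summed}) is at least
$\theta^{nN}$. Thus $|\mC^*| \, \theta^{nb} \ge \theta^{nN}$.
\end{proof}

\begin{remark}\label{two}
If $T=-T$, then $\spec(T) \subseteq [-1,1]$. Hence condition \ref{cA} always
holds with $\theta=2$ for a symmetric digit set.
\end{remark}

The value of $\theta$ allowed by \ref{cB} deteriorates as $n$ grows. The
following substitute, an instance of the rank method of \cite{Hae}, does not
depend on $n$ and needs no symmetry. It is used only in Section \ref{seceven}.

\begin{theorem}\label{rank}
Let $\theta>1$ be a real number, and assume the following.
\begin{enumerate}[label=(\Alph*),start=3]
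\item\label{cC} Over some field there is a matrix $\Phi$, with rows and columns
indexed by $D$, that has rank at most $|D|/\theta$, has non-zero diagonal
entries, and satisfies $\Phi(u,v)=0$ whenever $u-v \notin T \cup \{0\}$.
\end{enumerate}
Let $0 \le b \le N$. Then every code $\mC \subseteq G^n$ of depth at most $b$
has $|\mC^*| \ge \theta^{nN}|D|^{-nb}$.
\end{theorem}

\begin{proof}
For each $j$ choose a map $\iota_j:D \to G_j$ such that $\delta_j\circ\iota_j$
is the identity. Every $g \in G$ can be written in exactly one way as
$g=\sum_{j=1}^N\iota_j(g^{(j)})$ with $g^{(j)} \in D$. If $g \ne h$ and $j$ is
the largest index with $g^{(j)} \neq h^{(j)}$, then $g-h$ has weight $j$ and
leading digit $g^{(j)}-h^{(j)}$. For $x,y \in G^n$ define
$$\Psi(x,y):=\prod_{i=1}^n\prod_{j=1}^N \Phi\big(x_i^{(j)},y_i^{(j)}\big).$$
The matrix $\Psi$ is a Kronecker power of $\Phi$, so its rank is at most
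$(|D|/\theta)^{nN}$. Its diagonal entries are non-zero. By the previous
observation, $\Psi(x,y) \ne 0$ implies that $x-y$ is admissible.

Let $X \subseteq \mC$ be a set of representatives for
$\mC/(\mC \cap G_b^n)$. For distinct $x,y \in X$ the codeword $x-y$ lies
outside $G_b^n$, and so it is not admissible. Thus the restriction of $\Psi$ to
$X \times X$ is an invertible diagonal matrix, and
$$|\mC| \, |D|^{-nb} \le |X| \le (|D|/\theta)^{nN}.$$
Since $|\mC^*|=|D|^{nN}/|\mC|$, the theorem follows.
\end{proof}


\section{Codes from Diagonal Systems}\label{sectransfer}

In this section we translate the bounds for codes into bounds for the number of
variables of an anisotropic system.

\begin{notation}\label{notK}
Let $K$ be a finite extension of $\Q_p$, with ring of integers $\mO$,
uniformizer $\pi$ and residue field $\F_q$. For $K=\Q_p$ we take $\pi=p$. A
\textbf{period} for $k$ is a positive multiple $\ell$ of $k$ such that every
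element of $1+\pi^\ell\mO$ is a $k$-th power. Given a period $\ell$, we set
$$D:=\mO/\pi^\ell\mO, \qquad T:=\{u^k+\pi^\ell\mO \ : \ u \in \mO^\times\}.$$
Notice that every element of $\mO$ whose class lies in $T$ is the $k$-th power
of a unit.
\end{notation}

\begin{theorem}\label{transfer}
Assume that the system (\ref{system}) is anisotropic over $K$. Let $\ell$ be a
period for $k$, and let $\theta>1$ be such that $T$ satisfies one of the
conditions \ref{cA}, \ref{cB} and \ref{cC}. Then
$$n \ \le \ r\ell \ \frac{\ln q}{\ln \theta}.$$
\end{theorem}

\begin{proof}
After scaling the equations we may assume that the matrix $A=(a_{hi})$ has
entries in $\mO$. For $x \in K^n$ write $x^{[k]}$ for the column vector with
entries $x_1^k,...,x_n^k$. The continuous map $x \mapsto Ax^{[k]}$ has no zero
on the compact set $\mO^n \setminus \pi\mO^n$. Hence there is an integer
$b \ge 1$ such that
\begin{equation}\label{compact}
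Ax^{[k]} \notin \pi^{\ell b}\mO^r \qquad \mbox{for all } x \in \mO^n \setminus \pi\mO^n.
\end{equation}
Let $N \ge b$. We place ourselves in the setting of Notation \ref{notchain} by
putting
$$G:=\mO/\pi^{\ell N}\mO, \qquad G_j:=\pi^{\ell(N-j)}G, \qquad
\delta_j\big(\pi^{\ell(N-j)}u+\pi^{\ell N}\mO\big):=u+\pi^\ell\mO.$$
Let $\mC \subseteq G^n$ be the kernel of the homomorphism $G^n \to G^r$ defined
by $A$. Then
\begin{equation}\label{upper}
|\mC^*|=|G|^n/|\mC| \le |G|^r=q^{r\ell N}.
\end{equation}

We claim that $\mC$ has depth at most $b$. Let $y \in \mC$ be non-zero and
admissible. Put $j_i:=\omega(y_i)$ and $j:=\max_i j_i$. If $y_i=0$, set
$x_i:=0$. Otherwise $y_i$ is the class of $\pi^{\ell(N-j_i)}u_i$, where the
class of $u_i \in \mO$ lies in $T$. Thus $u_i$ is the $k$-th power of a unit.
As $k$ divides $\ell$, there is $x_i \in \mO$ with
$$x_i^k=\pi^{\ell(j-j_i)}u_i.$$
This $x_i$ is a unit when $j_i=j$, so $x \in \mO^n \setminus \pi\mO^n$. The
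vector $\pi^{\ell(N-j)}x^{[k]}$ reduces to $y \in \mC$, which means that
$Ax^{[k]} \in \pi^{\ell j}\mO^r$. By (\ref{compact}) we have $j<b$, and the
claim follows.

Theorem \ref{lp} or Theorem \ref{rank} now gives
$|\mC^*| \ge c \, \theta^{nN}$, where $c=\theta^{-nb}$ or $c=|D|^{-nb}$.
Combining this with (\ref{upper}) we obtain
$c \, \theta^{nN} \le q^{r\ell N}$ for all $N \ge b$. The positive constant $c$
does not depend on $N$. Taking $N$-th roots and letting $N \to \infty$ yields
$\theta^n \le q^{r\ell}$.
\end{proof}

To apply the theorem over $\Q_p$ we recall the classical description of the
$k$-th powers of units.

\begin{lemma}\label{units}
Let $p^\tau$ be the exact power of $p$ dividing $k$, and let $d:=\gcd(k,p-1)$.
Put $\gamma:=\tau+2$ if $p=2$ and $\tau \ge 1$, and $\gamma:=\tau+1$ otherwise.
\begin{enumerate}
\item The $k$-th powers in $\Z_p^\times$ form a union of $(p-1)/d$ residue
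classes modulo $p^\gamma$, and these classes are distinct modulo $p$.
\item Over $\Q_p$ the integer $k$ is a period for $k$, unless $p=k=2$. In the
latter case $4$ is a period.
\end{enumerate}
\end{lemma}

\begin{proof}
For odd $p$ the group $\Z_p^\times$ is the direct product of the group of
$(p-1)$-th roots of unity and $1+p\Z_p$. For $p=2$ it is the direct product of
$\{\pm1\}$ and $1+4\Z_2$. The logarithm identifies the second factor with
$p\Z_p$ or $4\Z_2$, respectively, and preserves congruence levels. This gives
part 1. By part 1, every multiple of $k$ that is at least $\gamma$ is a period.
We have $\tau+1 \le p^\tau \le k$. For $p=2$ and even $k \ge 4$ we also have
$\tau+2 \le k$, while $\gamma=3$ for $p=k=2$.
\end{proof}


\section{Artin's Conjecture in Odd Degree}\label{secodd}

If $-1$ is a $k$-th power in $K$, as is always the case for odd $k$, then the
digit set of Notation \ref{notK} is symmetric. We begin with the bound that
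follows from symmetry alone. It is strongest for small primes.

\begin{proposition}\label{small}
If $-1$ is a $k$-th power in $\Q_p$, then $\nu_p(r,k) \le rk\log_2 p$.
\end{proposition}

\begin{proof}
Since $-1$ is not a square in $\Q_2$, we do not have $p=k=2$. Thus $k$ is a
period by Lemma \ref{units}. By Remark \ref{two}, Theorem \ref{transfer}
applies with $\theta=2$.
\end{proof}

For the primes not dividing $k$ we can estimate the spectrum by Gauss sums.

\begin{lemma}\label{gauss}
Assume that $p \nmid k$. Let $H \subseteq \F_q^\times$ be the group of non-zero
$k$-th powers, and put
$$d:=\gcd(k,q-1), \qquad \theta_0:=\frac{q+(d-1)\sqrt q}{1+(d-1)\sqrt q}.$$
Then $\ell=k$ is a period, and the following hold.
\begin{enumerate}
\item $\spec(T) \subseteq \spec(H) \cup \{0\}$, where $H$ is regarded as a digit set in $(\F_q,+)$.
\item Every $\lambda \in \spec(T)$ satisfies $|\lambda| \le 1/(\theta_0-1)$.
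\item $\theta_0 \ge q^{1/d}$ and $\theta_0 \ge \sqrt q/d$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Hensel's lemma, a unit of $\mO$ is a $k$-th power if and only if its residue
lies in $H$. Hence $k$ is a period, and $T$ is the preimage of $H$ under
$D \to \F_q$. A character of $D$ that is non-trivial on the kernel of this map
sums to zero over $T$. Every other non-trivial character of $D$ comes from a
non-trivial character of $\F_q$. This proves part 1.

The group $H$ has index $d$ in $\F_q^\times$. For a non-trivial additive
character $\psi$ of $\F_q$ we have
$$\frac{1}{|H|}\sum_{h \in H}\psi(h)=\frac{1}{q-1}\sum_{\eta} \ \sum_{u \in \F_q^\times}\eta(u)\psi(u),$$
where $\eta$ runs over the $d$ characters of $\F_q^\times/H$. The inner sum is
$-1$ for trivial $\eta$. Otherwise it is a Gauss sum, of absolute value
$\sqrt q$ (see \cite[Chapter 5]{LN}). So the left-hand side has absolute value
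at most $(1+(d-1)\sqrt q)/(q-1)=1/(\theta_0-1)$, which gives part 2.

For part 3, let $z:=q^{1/(2d)}>1$. Clearing denominators, the inequality
$\theta_0 \ge z^2$ becomes $z^{2d}-z^2 \ge (d-1)z^d(z^2-1)$, that is,
$$z^2+z^4+\cdots+z^{2d-2} \ \ge \ (d-1)z^d.$$
Both sides are zero if $d=1$. For $d \ge 2$ this is the inequality between the
arithmetic and the geometric mean. Finally, the numerator of $\theta_0$ is at
least $q$ and its denominator is at most $d\sqrt q$.
\end{proof}

\begin{theorem}\label{tame}
Let $K$ be a finite extension of $\Q_p$ with residue field $\F_q$. If
$p \nmid k$ and $-1$ is a $k$-th power in $K$, then
$$\nu_K(r,k) \ \le \ rk\gcd(k,q-1) \qquad \mbox{for all } r \ge 1.$$
\end{theorem}

\begin{proof}
As $T=-T$, its spectrum is real. By Lemma \ref{gauss}, condition \ref{cA} holds
for $\theta_0 \ge q^{1/d}$. Now apply Theorem \ref{transfer} with $\ell=k$.
\end{proof}

Together, Proposition \ref{small} and Theorem \ref{tame} cover all primes.

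\begin{theorem}\label{main}
Let $k \ge 2$ and $r \ge 1$, and assume that $-1$ is a $k$-th power in $\Q_p$.
Then
$$\nu_p(r,k) \le rk^2 \qquad \mbox{and} \qquad \nu_p(r,k) \le 2rk\log_2(2k).$$
In particular, for every odd $k$ and every prime $p$, any $r$ diagonal forms of
degree $k$ over $\Q_p$ in more than $rk^2$ variables have a common non-trivial
zero.
\end{theorem}

\begin{proof}
If $p \nmid k$, the first bound follows from Theorem \ref{tame}. If $p$ divides
$k$, then $\log_2 p \le k$, and it follows from Proposition \ref{small}.

The second bound follows from Proposition \ref{small} when $p \le 4k^2$. Let
$p>4k^2$, so that $p \nmid k$, and put $\theta:=\sqrt p/k>2$. By Lemma
\ref{gauss} we have $\theta \le \theta_0$, and hence condition \ref{cA} holds
for $\theta$. Since $p=\theta^2k^2$, Theorem \ref{transfer} gives
\begin{equation*}
\nu_p(r,k) \le rk \, \frac{\ln p}{\ln\theta}=2rk\Big(1+\frac{\ln k}{\ln\theta}\Big) \le 2rk(1+\log_2k). \qedhere
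\end{equation*}
\end{proof}

\begin{example}[Three cubic equations]
The primes excluded in \cite{Ste} are $3$ and $7$. Proposition \ref{small}
gives $\nu_3(3,3) \le 14$ and $\nu_7(3,3) \le 25$, whereas (\ref{artin}) only
asks for $27$.
\end{example}

Placing $r$ copies of an anisotropic form on disjoint sets of variables
produces an anisotropic system. Therefore
\begin{equation}\label{lower}
\nu_K(r,k) \ge r \, \nu_K(1,k).
\end{equation}
For quadratic forms this shows that Theorem \ref{tame} is sharp.

\begin{corollary}\label{quadratic}
If $q \equiv 1 \pmod 4$, then $\nu_K(r,2)=4r$ for all $r \ge 1$.
\end{corollary}

\begin{proof}
Here $p$ is odd and $-1$ is a square in $K$, so Theorem \ref{tame} gives the
upper bound. If $u$ is a non-square unit, then
$x_1^2-ux_2^2+\pi x_3^2-\pi ux_4^2$ is anisotropic, and (\ref{lower}) gives the
lower bound.
\end{proof}

Next we determine the growth of $\nu(r,k):=\sup_p\nu_p(r,k)$ for large odd $k$.
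For one equation it is known that
\begin{equation}\label{tiet}
\limsup_{k \to \infty, \ k \text{ odd}} \ \frac{\nu(1,k)}{k\log_2k}=1.
\end{equation}
The lower bound is due to Chowla and Shimura \cite{CS}, and the upper bound to
Tiet\"av\"ainen \cite{Tie}. We will also use the following theorem of Bourgain,
Glibichuk and Konyagin \cite{BGK}. For every $\alpha>0$ there is $\beta>0$ such
that, for every sufficiently large prime $p$ and every subgroup
$H \subseteq \F_p^\times$ with $|H| \ge p^\alpha$, all $\lambda \in \spec(H)$
satisfy $|\lambda| \le p^{-\beta}$.

\begin{theorem}\label{asymptotic}
For every $\varepsilon>0$ there is $k_0$, depending only on $\varepsilon$, such
that
$$\nu(r,k) \le (1+\varepsilon) \, rk\log_2k \qquad \mbox{for all odd } k \ge k_0 \mbox{ and all } r \ge 1.$$
Consequently, for every $r \ge 1$,
$$\limsup_{k \to \infty, \ k \text{ odd}} \ \frac{\nu(r,k)}{rk\log_2k}=1.$$
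\end{theorem}

\begin{proof}
We may assume $\varepsilon<1$. For $p \le k^{1+\varepsilon}$ the required bound
on $\nu_p(r,k)$ is given by Proposition \ref{small}. Let $p>k^{1+\varepsilon}$,
and let $H$ be as in Lemma \ref{gauss}. If $k$ is large in terms of
$\varepsilon$, then so is $p$, and
$$|H| \ge \frac{p-1}{k} \ge \frac12 \, p^{\varepsilon/(1+\varepsilon)} \ge p^{\varepsilon/3}.$$
Let $\beta$ correspond to $\alpha=\varepsilon/3$ in the theorem just quoted.
The spectrum of $T$ is real, so by part 1 of Lemma \ref{gauss} condition
\ref{cA} holds with $\theta=1+p^\beta$. Theorem \ref{transfer} gives
$\nu_p(r,k) \le rk/\beta$, which is at most $rk\log_2k$ once
$k \ge 2^{1/\beta}$. This proves the first assertion. The second follows from
the first, together with (\ref{lower}) and (\ref{tiet}).
\end{proof}


\section{Systems of Even Degree}\label{seceven}

When $-1$ is not a $k$-th power, the spectrum of $T$ is no longer real. We use
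condition \ref{cB} for large primes and condition \ref{cC} for the others.

\begin{proposition}\label{large}
If $p \ge (5rk^2)^4$, then $\nu_p(r,k) \le 4rk$.
\end{proposition}

\begin{proof}
Assume the contrary. Setting some variables equal to zero, we obtain an
anisotropic system in exactly $n=4rk+1 \le 5rk$ variables. Since $p>k$, Lemma
\ref{gauss} applies, and it shows that condition \ref{cB} holds for
$\theta:=1+(\theta_0-1)/n$. Moreover,
$$\theta \ge \frac{\theta_0}{n} \ge \frac{\sqrt p}{5rk^2} \ge p^{1/4}.$$
Theorem \ref{transfer} gives $n \le 4rk$, a contradiction.
\end{proof}

\begin{proposition}\label{anyp}
Let $\gamma$ and $d$ be as in Lemma \ref{units}, let $t:=(p-1)/d$, and let
$\ell \ge \gamma$ be a multiple of $k$. Then
$$\nu_p(r,k) \ \le \ \frac{r\ell\ln p}{-\ln(1-t/p^\gamma)} \ \le \ \frac{r\ell \, p^\gamma\ln p}{t}.$$
\end{proposition}

\begin{proof}
Put $L:=p^\gamma$. Let $S \subseteq \{0,...,L-1\}$ consist of $0$ and of the
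representatives of the $t$ classes in part 1 of Lemma \ref{units}. The $t+1$
elements of $S$ are distinct modulo $p$. The linear system
$$\sum_{a \in S}c_a \, a^i=0, \qquad 0 \le i<t,$$
has a non-zero solution over $\F_p$. By Vandermonde's determinant, any $t$ of
its columns are independent, and so $c_0 \ne 0$. For $i<t<p$ the binomial
coefficient $\binom ai$ is, modulo $p$, a polynomial of degree $i$ in $a$.
Hence $\sum_a c_a\binom ai=0$ for $i<t$. In other words, $(X-1)^t$ divides
$c(X):=\sum_{a \in S}c_aX^a$.

Let $\Phi_0$ be the matrix of multiplication by $c(X)$ on $\F_p[X]/(X^L-1)$,
with respect to the basis $1,X,...,X^{L-1}$. Since $X^L-1=(X-1)^L$, its rank is
at most $L-t$. Its diagonal entries equal $c_0$, and $\Phi_0(u,v)=0$ unless
$u-v$ is congruent modulo $L$ to an element of $S$.

By Lemma \ref{units}, $\ell$ is a period. Write the elements of $D=\Z/p^\ell\Z$
as $u+Lu'$, with $0 \le u<L$ and $0 \le u'<p^\ell/L$. Define
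$$\Phi(u+Lu', \, v+Lv'):=\begin{cases}\Phi_0(u,v) & \mbox{if } u'=v', \\ 0 & \mbox{otherwise.}\end{cases}$$
This matrix has rank at most $|D|(1-t/L)$ and non-zero diagonal entries. At a
non-zero entry off the diagonal we have $u'=v'$ and $u \ne v$. The difference
of the two indices is then congruent modulo $L$ to a non-zero element of $S$,
and so it lies in $T$. Thus condition \ref{cC} holds with
$\theta=(1-t/L)^{-1}$, and the first inequality follows from Theorem
\ref{transfer}. The second one follows from $-\ln(1-z) \ge z$.
\end{proof}

We collect the consequences for even degrees in one statement.

\begin{theorem}\label{even}
Let $k$ be even and $r \ge 1$, and let $\tau$ and $d$ be as in Lemma
\ref{units}. For every prime $p$,
$$\nu_p(r,k) \ \le \ 5rk^2\ln(5rk^2).$$
Moreover, $\nu_p(r,k) \le rk^2$ in each of the following cases.
\begin{enumerate}
\item $p \equiv 1 \pmod{2^{e+1}}$, where $2^e$ is the exact power of $2$ dividing $k$.
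\item $p=2$, and $k$ is not a power of $2$.
\item $p$ is odd, and $k \ge p^\tau d \, (1+\ln p)$.
\item $k \ge 4$, and $p \ge (5rk^2)^4$.
\end{enumerate}
\end{theorem}

\begin{proof}
In case 1 the field $\Q_p$ contains a primitive $2^{e+1}$-th root of unity. Its
$k$-th power is $-1$, so Theorem \ref{main} applies. Case 4 follows from
Proposition \ref{large}.

For odd $p$, Proposition \ref{anyp} with $\ell=k$ gives
\begin{equation}\label{oddp}
\nu_p(r,k) \le rk \, p^\tau d \ \frac{p\ln p}{p-1} \le rk \, p^\tau d \, (1+\ln p),
\end{equation}
which settles case 3. For $p=2$ it gives
\begin{equation}\label{evenp}
\nu_2(r,k) \le r\ell \, 2^{\tau+2}\ln 2,
\end{equation}
where $\ell=k$ if $k \ge 4$, and $\ell=4$ if $k=2$. In case 2 we have $\ell=k$
and $2^\tau \le k/3$. The claim then follows from $4\ln2<3$.

It remains to prove the general bound. For $p=2$, (\ref{evenp}) gives
$\nu_2(r,k) \le 8rk^2\ln 2$, which is enough. For $p \ge (5rk^2)^4$ we use
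Proposition \ref{large}. For the remaining primes, $p^\tau d$ divides $k$, and
so (\ref{oddp}) gives
$\nu_p(r,k) \le rk^2(1+4\ln(5rk^2)) \le 5rk^2\ln(5rk^2)$.
\end{proof}

\begin{remark}
By (\ref{oddp}) and (\ref{evenp}), over each fixed field $\Q_p$ the inequality
(\ref{artin}) holds up to a factor that depends on neither $r$ nor $k$. We have
not been able to remove this factor in general. For instance, for $k=2$ and
$p=3$ we obtain from (\ref{lower}) and Proposition \ref{anyp} only
$4r \le \nu_3(r,2)<5.42 \, r$.
\end{remark}


\section{Non-Singular Solutions}\label{secns}

Let $a_1,...,a_n \in \Q_p^r$ be the columns of the coefficient matrix of
(\ref{system}). A solution $x$ is \textbf{non-singular} if the Jacobian matrix
has rank $r$ at $x$, that is, if the columns $a_i$ with $x_i \ne 0$ span
$\Q_p^r$. Our proofs made no use of such solutions, but their existence can be
deduced afterwards, with no loss in the number of variables.

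\begin{proposition}\label{ns}
Let $c$ be a real number with $\nu_p(j,k) \le cj$ for all $1 \le j \le r$.
Assume that for every proper subspace $U \subsetneq \Q_p^r$ there are more than
$c \, (r-\dim U)$ indices $i$ with $a_i \notin U$. Then (\ref{system}) has a
non-singular solution over $\Q_p$.
\end{proposition}

\begin{proof}
Among all solutions, including zero, choose $x$ so that the span $U$ of the
columns indexed by $I:=\{i : x_i \ne 0\}$ has the largest dimension. Suppose
that $U \ne \Q_p^r$, and let $J:=\{i : a_i \notin U\}$, a set disjoint from
$I$. The images in $\Q_p^r/U$ of the columns indexed by $J$ define a diagonal
system of $r-\dim U$ equations in more than $c \, (r-\dim U)$ variables. It has
a non-zero solution $(z_i)_{i \in J}$, and so
$$\sum_{i \in J}z_i^ka_i=\sum_{i \in I}w_ia_i \qquad \mbox{for some } w_i \in \Q_p.$$
The non-zero $k$-th powers form an open subset of $\Q_p$. Hence, for a
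sufficiently small $\xi \neq 0$, we can write $x_i^k-\xi^kw_i=(x_i')^k$ with
$x_i' \ne 0$ for all $i \in I$. Put $x_i':=\xi z_i$ for $i \in J$, and
$x_i':=0$ for the remaining indices. Then $x'$ is a solution, and the columns
$a_i$ with $x_i' \neq 0$ span a space strictly larger than $U$. This
contradicts the choice of $x$.
\end{proof}

\begin{corollary}
Let $k \ge 3$ be odd, and let (\ref{system}) have rational coefficients. Assume
that its coefficient matrix contains more than $\min\{k^2, \, 2k\log_2(2k)\}$
invertible $r \times r$ submatrices on pairwise disjoint sets of columns. Then
the system has a non-singular solution over $\Q_p$ for every prime $p$.
\end{corollary}

\begin{proof}
Each invertible submatrix has at least $r-\dim U$ columns outside a given
subspace $U \subseteq \Q_p^r$. The result therefore follows from Theorem
\ref{main} and Proposition \ref{ns}.
\end{proof}


\end{document}
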